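# Surgery Congruences and Indistinguishable Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two manifolds of odd dimension at least five are shown to have the same invariants in every TQFT if they come from surgery on links whose quadratic forms are elementarily equivalent over every finite quotient of the group ring. In particular, eight times the Wall group acts invisibly for every fundamental group, and there are infinite families of nonhomeomorphic manifolds which no TQFT separates. Fake lens spaces of odd order are classified up to this equivalence.

## 1. Introduction

In [GRW26], Gripaios and Randal-Williams prove that no topological quantum field theory, or TQFT, detects connected sum with a homotopy $(4k-1)$-sphere which bounds a parallelizable manifold. In the language of surgery, the simply connected Wall group $L_{4k}(\mathbb Z)$ acts invisibly. Their theorem is unusual in applying to all theories. The earlier limits on what a TQFT can see concern Reshetikhin–Turaev theories [Fun13], unitary theories [KT08], or even-dimensional semisimple theories [RSP22]. Novey's recent theorem that homotopy types need not be distinguished [Nov26] likewise concerns "ordinary" theories, which satisfy a semisimplicity condition.

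Since there are finitely many homotopy spheres in each of these dimensions, [GRW26] produces only finite sets of indistinguishable manifolds. This leaves two questions. Can a TQFT see the action of the Wall group $L^s_{d+1}(\mathbb Z\pi)$ of a general fundamental group, which is measured by the $\rho$-invariant? And do all TQFT's together determine a manifold, say with finite fundamental group, up to finitely many possibilities?

We answer both in odd dimensions $d\ge5$, with no hypothesis on the theory or its ground field. For every $\pi$, the subgroup $8L^s_{d+1}(\mathbb Z\pi)$ acts invisibly. Hence every closed oriented manifold of dimension $4k+3\geq 7$ with torsion in its fundamental group, for instance $\mathbb{RP}^7$, is indistinguishable from infinitely many others. For fake lens spaces of odd order we find the exact answer: TQFT's see the simple homotopy type and the normal bordism class, and nothing else. We also give manifolds with fundamental group $\mathbb Z/23$ which are indistinguishable but not homotopy equivalent.

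From [GRW26] we take the idea of regluing along a fixed hypersurface and using that its state space is finite-dimensional. Their proof then rests on the failure of residual finiteness of certain mapping class groups [KRW20], which comes from a theorem of Deligne. We use instead a direct congruence between linking forms, and recover their result for vector space valued theories along the way. The passage from local equivalence to equality of invariants has a precedent in Funar's torus bundles [Fun13].

Section 2 fixes definitions and attaches a manifold to each quadratic form over the group ring. Section 3 proves the congruence theorem and applies it to Wall groups and homotopy types. Section 4 builds TQFT's from a nilpotent Frobenius algebra and uses them to classify fake lens spaces. Some remarks are collected in Section 5.

## 2. TQFT's and Surgery on Quadratic Forms

Manifolds are compact and oriented, and smooth until Section 4. Throughout,
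$$d=2q+1\ge5,\qquad \epsilon=(-1)^{q+1}.$$

**Definition 1.** A *TQFT* is a symmetric monoidal functor $\mathcal Z$ from the $d$-dimensional oriented cobordism category to finite-dimensional vector spaces, or super vector spaces, over some field. Two cobordisms with the same ends are *indistinguishable* if every TQFT assigns them the same linear map.

Let $R$ be a ring with involution, and write $\psi^*$ for the conjugate transpose of a matrix. A *form* of rank $r$ over $R$ is an $r\times r$ matrix $\psi$, taken modulo the matrices $\chi-\epsilon\chi^*$. It may be singular. Put $\lambda_\psi=\psi+\epsilon\psi^*$. A form is the same as the data
$$(\lambda_\psi)_{ij}\in R\quad(i<j),\qquad \mu_i=\psi_{ii}\in R/\{a-\epsilon\bar a\},$$
and it has an upper triangular representative. The *hyperbolic plane* is $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We write $E_r(R)$ for the group generated by the elementary matrices. If $R$ is finite and commutative, then $E_r(R)=SL_r(R)$.

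Fix a connected cobordism $M$ of dimension $d$, with fundamental group $\pi$. Give $\mathbb Z\pi$ the involution $g\mapsto g^{-1}$. Let $\mathcal L$ be a framed link of $r$ $q$-spheres in the interior of $M$. A *spanning system* for $\mathcal L$ consists of $r$ generically immersed framed $(q+1)$-disks in $M\times(0,1]$, each joined to the base point by a path, whose framed boundary is $\mathcal L\times 1$. Wall's intersection and self-intersection numbers of the disks [Wal99, Ch. 5] are the data $\lambda_{ij}$ and $\mu_i$ of a form over $\mathbb Z\pi$. If this form is $\psi$, we call $\mathcal L$ a *$\psi$-link*.

Every form occurs, by the construction in [Wal99, Theorem 5.8] or by Proposition 2 below. Let $M_\psi$ be the result of surgery on a $\psi$-link.

**Proposition 1.** *Up to diffeomorphism relative to the boundary, $M_\psi$ depends only on $\psi$. If $E\in E_r(\mathbb Z\pi)$, then $M_{E^*\psi E}\cong M_\psi$.*

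*Proof.* Let $\mathcal L$ and $\mathcal L'$ be $\psi$-links. Place a spanning system for $\mathcal L$ in $M\times(0,1]$, and a reflected spanning system for $\mathcal L'$ in $M\times[-1,0)$. Tube corresponding disks together along their base paths. This gives framed immersed cylinders $S^q\times I$ running from $\mathcal L'$ to $\mathcal L$. Reflection changes the sign of every double point, so the form of the cylinders is $\psi-\psi=0$.

The cylinders are simply connected and have dimension $q+1\ge3$. So the Whitney trick removes all double points by a regular homotopy fixed on the boundary, and we obtain a framed concordance. Its codimension is at least three. By Hudson's theorem [Hud70], a diffeomorphism of $M\times[-1,1]$, fixed on one end and on the side, carries it to a product. Hence a diffeomorphism of $M$, fixed on $\partial M$, carries one framed link to the other.

For the second statement, slide the $i$th component over the $j$th along an arc representing $g\in\pi$, with either orientation. This does not change the surgered manifold. The new component bounds the boundary connected sum of the $i$th disk with a parallel copy of the $j$th. Intersection numbers are sesquilinear, and $\mu(D+D')=\mu(D)+\mu(D')+\lambda(D,D')$. So the form changes by the elementary matrix with off-diagonal entry $\pm g$. These matrices generate $E_r(\mathbb Z\pi)$. ∎

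Suppose $\lambda_\psi$ is invertible and has trivial Whitehead torsion. Then $\psi$ represents an element $x\in L^s_{d+1}(\mathbb Z\pi)$, and every element arises in this way. In this case $M_\psi$ is the manifold given by Wall realization. It is simple homotopy equivalent to $M$, and its diffeomorphism type relative to the boundary depends only on $x$ [Wal99, Theorems 5.8 and 10.5]. We write it $M+x$. In particular $M+0\cong M$.

## 3. Congruences and the Action of the Wall Group

We first present all the $M_\psi$ of a given rank by regluing along a single hypersurface. Choose generators $y_1,\dots,y_n$ of $\pi$, and let $F\to\pi$ be the corresponding map from the free group. Let $e_{ij}$ denote the matrix units.

**Proposition 2.** *Fix $r$. There are*

- *a decomposition $U\cup_Y U'$ of a cobordism along a closed $2q$-manifold $Y=\partial U$,*
- *diffeomorphisms $\phi_{ij}$ of $Y$, for $1\le i\le j\le r$, and*
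- *a homomorphism $w\mapsto a_w$ from $F$ to the orientation-preserving diffeomorphisms of $Y$,*

*with the following property. Put $\phi_{ij}(w)=a_w\phi_{ij}a_w^{-1}$. If $\phi$ is any finite product $\prod_t\phi_{i_tj_t}(w_t)^{s_t}$ with $s_t=\pm1$, and $g_t\in\pi$ is the image of $w_t$, then*
$$U\cup_\phi U'\cong M_\psi,\qquad\text{where }\ \psi=\sum_t s_t\,g_t\,e_{i_tj_t}.$$

*Proof.* Let $H\subset M$ be a regular neighborhood of a wedge of $n+1$ circles. The first $n$ circles represent the $y_k$, and the last, $z$, is null-homotopic in $M$. Then $\Sigma=\partial H$ has fundamental group $F*\langle z\rangle$. Choose a ball $B\subset\Sigma$ containing the base point and a trivial framed link $S$ of $r$ $(q-1)$-spheres. Let $Y$ be the result of surgery on $\Sigma$ along $S$.

Let $b$ be a loop of framed embeddings of $S$ in $\Sigma$, based at the inclusion. Its track lies in a collar $\Sigma\times I$. Close off the track on both sides of the collar with standard $q$-disks, obtaining a framed link $\mathcal L(b)$ of $q$-spheres in $M$. The constant loop gives the trivial link.

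Extend $b$ to an ambient isotopy $f_t$ of $\Sigma$. Then $f_1$ fixes a neighborhood of $S$, so it extends by the identity to a diffeomorphism $\phi(b)$ of $Y$. The extensions may be chosen so that concatenation and reversal of loops correspond to composition and inversion.

Surgery on a component of $\mathcal L(b)$ inserts $D^{q+1}\times S^q$. Cut $D^{q+1}$ into two half-balls and a middle piece $D^q\times I$, matching the two closing disks and the track. The half-balls, together with the two sides of the collar, form manifolds $U$ and $U'$ independent of $b$. The isotopy $f_t$ identifies the remainder with the mapping cylinder of $\phi(b)$. Thus surgery on $\mathcal L(b)$ gives $U\cup_{\phi(b)}U'$.

Next we define loops $b_{ij}$. Push a finger from $S_i$ along an arc representing $z$ until it touches $S_j$ at one point. When $i=j$ this is a second point of $S_i$. The two sheets span a plane of dimension $2q-2$ in the $2q$-manifold $\Sigma$. Moving the fingertip in the normal 2-plane gives a 2-disk of framed immersions, all of which are embeddings except the central one. The loop $b_{ij}$ goes out along the finger, around the boundary of this disk, and back.

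Contracting $b_{ij}$ across the disk gives a regular homotopy from the trivial link to $\mathcal L(b_{ij})$. Its track in $M\times I$ has exactly one double point. This point is transverse, lies on components $i$ and $j$, and has as its group element the image of $z$. Orient $b_{ij}$ so that its sign is positive, and put $\phi_{ij}=\phi(b_{ij})$.

Sliding a foot of the 1-handle $z$ around $y_k$ gives a diffeomorphism of $\Sigma$ which fixes $B$ pointwise, sends $z$ to $zy_k$, and fixes each $y_l$ in $\pi_1\Sigma$. Since $F$ is free, these define a homomorphism $w\mapsto a_w$ with $(a_w)_*z=zw$. Extend $a_w$ over $Y$ by the identity.

The loop $a_w\circ b_{ij}$ has $\phi(a_w\circ b_{ij})=\phi_{ij}(w)$. Its contraction has one positive double point, whose group element is the image of $zw$, which equals the image of $w$. Finally, a concatenation of these loops and their inverses can be contracted one factor at a time. Adding the standard disks bounded by the trivial link gives a spanning system, whose form is the sum of the contributions of the factors. ∎

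**Definition 2.** Two forms $\psi,\psi'$ of rank $r$ over $\mathbb Z\pi$ are *locally equivalent* if, for every $m\ge1$ and every finite quotient $G$ of $\pi$, there is $E\in E_r((\mathbb Z/m)[G])$ with $E^*\psi E=\psi'$ as forms over $(\mathbb Z/m)[G]$.

**Theorem 1.** *If $\psi$ and $\psi'$ are locally equivalent, then $M_\psi$ and $M_{\psi'}$ are indistinguishable.*

*Proof.* Suppose $\mathcal Z(M_\psi)\ne\mathcal Z(M_{\psi'})$. Choose bases of the state spaces, homogeneous in the super case. Let $A$ be the subring of the ground field generated by the inverse of one nonzero entry of $\mathcal Z(M_\psi)-\mathcal Z(M_{\psi'})$ and by the entries of
$$\mathcal Z(U),\quad \mathcal Z(U'),\quad \mathcal Z(\phi_{ij})^{\pm1},\quad \mathcal Z(a_{y_k})^{\pm1}.$$
By Proposition 2, $\mathcal Z(M_\theta)$ has entries in $A$ for every form $\theta$ of rank $r$.

Choose a maximal ideal $\mathfrak m\subset A$. The ring $A$ is finitely generated, so the field $A/\mathfrak m$ is finite. Write $\overline{\mathcal Z}$ for reduction modulo $\mathfrak m$. By construction,
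$$\overline{\mathcal Z}(M_\psi)\neq\overline{\mathcal Z}(M_{\psi'}).$$

The matrices $\overline{\mathcal Z}(\phi_{ij})$ and $\overline{\mathcal Z}(a_w)$ lie in a finite group. Let $m$ be its exponent, and let $K\subset F$ be the kernel of $w\mapsto\overline{\mathcal Z}(a_w)$. For $w\in F$ and $\kappa\in K$ we have
$$\overline{\mathcal Z}\big(\phi_{ij}(w)^m\big)=1,\qquad \overline{\mathcal Z}\big(\phi_{ij}(w)\,\phi_{ij}(w\kappa)^{-1}\big)=1 .$$
Let $\bar K$ be the image of $K$ in $\pi$. It is a normal subgroup of finite index.

Append either of the two displayed words to a word presenting $M_\theta$. By Proposition 2, this shows that $\overline{\mathcal Z}(M_\theta)$ is unchanged when we add $mg$ or $g-gk$ to an entry $\theta_{ij}$ with $i\le j$, for any $g\in\pi$ and $k\in\bar K$. These elements additively generate the kernel of
$$\mathbb Z\pi\longrightarrow R=(\mathbb Z/m)[\pi/\bar K].$$
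Hence $\overline{\mathcal Z}(M_\theta)$ depends only on the form over $R$ induced by $\theta$.

Now choose $E\in E_r(R)$ with $E^*\psi E=\psi'$ over $R$. Being a product of elementary matrices, $E$ lifts to some $\tilde E\in E_r(\mathbb Z\pi)$. By Proposition 1,
$$\overline{\mathcal Z}(M_\psi)=\overline{\mathcal Z}(M_{\tilde E^*\psi\tilde E})=\overline{\mathcal Z}(M_{\psi'}),$$
a contradiction. ∎

**Theorem 2.** *Let $x,y\in L^s_{d+1}(\mathbb Z\pi)$. Then $M+(y+x)$ and $M+y$ are indistinguishable in each of the following cases:*

*(i) $x$ is divisible by $8$;*

*(ii) $d\equiv3\pmod4$ and $x$ comes from $L_{d+1}(\mathbb Z)$;*

*(iii) $\pi$ is abelian of odd order and $x$ maps to zero in $L_{d+1}(\mathbb Z)$.*

*In particular, if $\pi$ is abelian of odd order and $d\equiv3\pmod 4$, the whole Wall group acts invisibly.*

Case (ii) is the theorem of [GRW26] for these target categories.

*Proof.* Local equivalence is preserved by direct sums and by negation. By Theorem 1, it therefore suffices to find a representative of $x$ which is locally equivalent to a representative of $0$.

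(i) We use the classical four-square argument from the theory of Witt groups. Write $x=8[\psi]$. Given $m$, choose $a,b,c,e$ with $a^2+b^2+c^2+e^2\equiv-1\pmod m$. Let $Q$ be the matrix of multiplication by the corresponding quaternion. Over $\mathbb Z/m$ we have $Q^{T}Q=-1$ and $\det Q=1$. So $Q\in E_4(\mathbb Z/m)$, and $Q\otimes1_r$ is a product of elementary matrices. It carries $\psi^{\oplus4}$ to $(-\psi)^{\oplus4}$. Thus $\psi^{\oplus8}$ is locally equivalent to $\psi^{\oplus4}\oplus(-\psi)^{\oplus4}$, which represents $0$.

(ii) The group $L_{d+1}(\mathbb Z)$ is generated by the $E_8$ lattice. Over each ring of $p$-adic integers, an even unimodular lattice of rank $8$ and determinant $1$ is a sum of four hyperbolic planes. An isometry between the two has determinant $\pm1$. We may make this $+1$ by exchanging the basis vectors of one plane. So for every $m$ there is an isometry in $SL_8(\mathbb Z/m)=E_8(\mathbb Z/m)$.

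(iii) Add hyperbolic planes to a representative $\psi$ and make an integral change of basis. We may then assume that the augmentation of $\psi$ is a nonempty sum $\eta$ of hyperbolic planes.

Since $\lambda_\psi$ is simple, $\det\lambda_\psi=\pm g$ for some $g\in\pi$. The rank is even, so this determinant is self-conjugate. As $|\pi|$ is odd, $g=1$. Applying the augmentation gives $\det\lambda_\psi=\det\lambda_\eta$.

It suffices to find an isometry of determinant $1$ between $\eta$ and $\psi$ over $(\mathbb Z/m)[\pi]$. As a ring with involution, this is a product of rings $R$ whose quotient by the radical $J$ is one of the following:

(a) two fields exchanged by the involution;

(b) a finite field with nontrivial involution;

(c) a finite field with trivial involution.

In cases (a) and (b), nonsingular forms of equal rank over $R/J$ are isometric. In case (c), each $g\in\pi$ equals its inverse in $R/J$, hence equals $1$ there, so $\psi=\eta$ over $R/J$. If in case (c) the residue characteristic is $2$, then $1+J$ is a $2$-group and $\pi$ maps trivially to $R$ itself. Then $\psi=\eta$ over $R$, and there is nothing to prove. We exclude this case from now on.

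Isometries lift through $J$. Indeed, if $\nu$ has entries in $J^k$, then $1+\lambda_\eta^{-1}\nu$ carries $\eta$ to $\eta+\nu$ as a form modulo $J^{2k}$, and we may iterate. So there is $E\in GL(R)$ with $E^*\eta E=\psi$, and in case (c) we may take $E\equiv1\pmod J$.

The element $\delta=\det E$ satisfies $\delta\bar\delta=1$. Choose $c\in R$ so that $u=c+\delta\bar c$ is a unit. In case (a), lift $(1,0)$. In case (b), use the independence of the two field automorphisms. In case (c), take $c=1$. Then $\delta=u/\bar u$. The isometry $\operatorname{diag}(u,\bar u^{-1})$ of one hyperbolic plane also has determinant $u/\bar u$. Multiplying $E$ on the left by its inverse gives an isometry of determinant $1$.

The last assertion follows from (ii) and (iii), because $L_{d+1}(\mathbb Z)$ splits off from $L^s_{d+1}(\mathbb Z\pi)$. ∎

**Corollary 1.** *Let $M$ be closed and connected, of dimension $4k+3\ge7$, and suppose $\pi_1M$ is not torsion-free. Then infinitely many pairwise nonhomeomorphic smooth manifolds are simple homotopy equivalent to $M$ and indistinguishable from it.*

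*Proof.* Chang and Weinberger [CW03] show that the $L^2$ $\rho$-invariant is an oriented homeomorphism invariant. They also show that, under this hypothesis, there are $x\in L^s_{4k+4}(\mathbb Z\pi)$ and $c\neq0$ with
$$\rho^{(2)}(M+jx)=\rho^{(2)}(M)+jc\qquad(j\in\mathbb Z).$$
So $|\rho^{(2)}|$ takes infinitely many values on the manifolds $M+8jx$. Apply Theorem 2(i). ∎

Theorem 1 also applies to singular forms, and these can change the homotopy type.

**Corollary 2.** *In every odd dimension $d\ge5$ there are indistinguishable closed manifolds with fundamental group $\mathbb Z/23$ which are not homotopy equivalent.*

*Proof.* Let $M$ be a lens space with $\pi=\mathbb Z/23$, and let $\zeta$ be a primitive $23$rd root of unity. The class group of $\mathbb Z[\zeta]$ has order $3$, and complex conjugation acts on it by inversion. By Rim's theorem [Mil71, §3], a nonprincipal ideal $\mathfrak a$ is induced from a projective $\mathbb Z\pi$-module $P$ of rank one. Since $P\oplus P^{-1}$ is free, $P$ is the kernel of an idempotent $2\times2$ matrix $e$. Put $e_0=\operatorname{diag}(1,0)$ and
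$$\psi=\begin{pmatrix}0&e\\0&0\end{pmatrix},\qquad\psi_0=\begin{pmatrix}0&e_0\\0&0\end{pmatrix}.$$

Over a finite commutative ring, projective modules of rank one are free. So over $(\mathbb Z/m)[\pi]$ we have $TeT^{-1}=e_0$ for some $T$. After multiplying $T$ by a diagonal matrix, we may assume $\det T=1$. Then $\operatorname{diag}(T^*,T^{-1})$ has determinant $1$ and carries $\psi$ to $\psi_0$. By Theorem 1, $M_\psi$ and $M_{\psi_0}$ are indistinguishable.

The universal cover of $M$ is a sphere. The homology sequence of the trace of the surgery therefore gives $H_q(\widetilde{M_\theta})=\operatorname{coker}\lambda_\theta$ for any form $\theta$. For $\psi_0$ this module is free. For $\psi$ it is the sum of $P$ and its conjugate dual. Over $\mathbb Z[\zeta]$ that sum has Steinitz class $[\mathfrak a][\bar{\mathfrak a}]^{-1}=[\mathfrak a]^2\ne1$, so it is not free. ∎

## 4. Fake Lens Spaces

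To show that nothing more is invisible, we need a supply of theories. In this section manifolds and TQFT's are piecewise linear, since that is the category in which Wall classifies fake lens spaces.

Theorem 2 remains true in this category. A regular neighborhood of the 2-skeleton of $M$ is smoothable and has fundamental group $\pi$. Wall realization can be carried out inside it, relative to its boundary, and a PL theory restricts to a smooth one. Moreover, $L_{d+1}(\mathbb Z)$ now acts trivially, because PL homotopy $d$-spheres are standard.

Let $\alpha$ be an $\mathbb F_2$-valued invariant of closed connected $d$-manifolds. For a closed connected $(d-1)$-manifold $Y$, consider the matrix $\alpha(X\cup_YX')$. Its rows and columns are indexed by the connected manifolds with boundary identified with $Y$ and with $\bar Y$ respectively. We say that $\alpha$ has *finite rank* if this matrix has finite rank for every $Y$.

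The next construction combines the universal construction of [BHMV95] with a local Frobenius algebra. Sawin [Saw95] computed that the handle element of such an algebra is its dimension times a generator of the socle. For $\mathbb F_2[t]/(t^2)$ it is therefore zero. Theories in which closing a loop contributes a factor of zero also appear in Kerler's half-projective TQFT's [Ker98].

**Proposition 3.** *Suppose $\alpha$ has finite rank and vanishes whenever $H_1(M;\mathbb F_2)\ne0$. Then there is a TQFT over $\mathbb F_2$ whose value on each closed connected $M$ is $\alpha(M)$.*

*Proof.* For connected $Y$, let $V(Y)$ be the span of the connected manifolds bounded by $Y$, modulo the kernel of the pairing defined by $\alpha$. Then $V(Y)$ and $V(\bar Y)$ are dual finite-dimensional spaces.

Let $W$ be connected, with boundary components $\bar Y_1,\dots,\bar Y_n$. The formula
$$\tau_W(X_1,\dots,X_n)=\alpha(W\cup X_1\cup\dots\cup X_n)$$
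defines a multilinear form on the spaces $V(Y_i)$, because in each variable it is the pairing with a connected manifold. For the same reason, gluing two different connected manifolds along one boundary component contracts their forms. If instead we glue two boundary components of $W$ to each other, the resulting manifold has $\tau=0$, since each of its closures contains a nonseparating hypersurface.

Let $A=\mathbb F_2[t]/(t^2)$, with the functional $\mu(1)=\mu(t)=1$. For the pairing $\mu(ab)$, the basis dual to $1,t$ is $t,1+t$. So the handle element is
$$1\cdot t+t(1+t)=0.$$
Put $\sigma_n(a_1,\dots,a_n)=\mu(a_1\cdots a_n)$. Contracting one variable of $\sigma_n$ with one variable of $\sigma_k$ gives $\sigma_{n+k-2}$. Contracting two variables of the same $\sigma_n$ inserts the handle element, and so gives zero.

Define $\mathcal Z(Y)=V(Y)\otimes A$ and $\mathcal Z(W)=\tau_W\otimes\sigma_n$. Take tensor products over connected components, and use the duality to turn forms into linear maps. Cylinders then give identity maps.

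Any composition can be carried out one boundary component at a time. A step which joins different components is respected by both $\tau$ and $\sigma$. A step which joins a component to itself gives zero on both sides. So $\mathcal Z$ is a symmetric monoidal functor. For closed connected $M$ we get $\mathcal Z(M)=\alpha(M)\mu(1)=\alpha(M)$. ∎

A *fake lens space* is a closed manifold $L$ with finite cyclic fundamental group and universal cover a sphere. Let $\pi=\pi_1L$ have odd order $N>1$. Let $\mathcal R$ be the complex representation ring of $\pi$ modulo the regular representation, and let $\mathcal R^\epsilon$ be the $\epsilon$-eigenspace of conjugation. Wall's invariant $\rho(L)$ lies in $\mathbb Q\otimes\mathcal R^\epsilon$. We use the following facts from [Wal99, §§13A, 14B, 14E]; see also [MW11].

(W1) If $L$ and $L'$ are bordant over $B\pi$, then $\rho(L')-\rho(L)$ is the multisignature of the bordism, and so lies in $\mathcal R^\epsilon$.

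(W2) Let $h:L'\to L$ be an orientation-preserving simple homotopy equivalence. The class of $\rho(L')-\rho(L)$ in $(\mathbb Q\otimes\mathcal R^\epsilon)/4\mathcal R^\epsilon$ has odd order. It vanishes exactly when $h$ is normally bordant to the identity, that is, when $h$ lies in the orbit of the identity under $L^s_{d+1}(\mathbb Z\pi)$.

(W3) The differences $\rho(L+x)-\rho(L)$ fill out $4\mathcal R^\epsilon$.

**Theorem 3.** *For oriented fake lens spaces $L$ and $L'$ of dimension $d\geq5$ and odd order $N$, the following are equivalent:*

*(i) $L$ and $L'$ are indistinguishable;*

*(ii) every TQFT over $\mathbb F_2$ takes the same value on $L$ and $L'$;*

*(iii) there is an orientation-preserving simple homotopy equivalence $L'\to L$ under which $\rho(L')-\rho(L)\in\mathcal R^\epsilon$;*

*(iv) $L'\cong L+x$ for some $x\in L^s_{d+1}(\mathbb Z\pi)$.*

*Proof.* Under (iii), the class in (W2) is killed by $4$ and has odd order, so (iv) holds. Theorem 2(iii), with the triviality of the action of $L_{d+1}(\mathbb Z)$, shows that (iv) implies (i). Clearly (i) implies (ii). It remains to deduce (iii) from (ii).

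Fix a prime $\ell\equiv1\pmod N$. To a closed connected manifold $M$ and a map $f:M\to B\pi$, attach the following data:

- the class of $(M,f)$ in $\Omega_d^{PL}(B\pi)$, a finite group because $d$ is odd;
- for each nontrivial character $\chi:\pi\to\mathbb F_\ell^\times$, the $2N$th power of the Reidemeister torsion of $M$ with coefficients in $f^*\chi$, taken to be $0$ if the complex is not acyclic.

Taking the $2N$th power removes the usual indeterminacy of the torsion. Let $D(M)$ be the set of data that occur as $f$ varies. Put $\alpha(M)=1$ if $H_1(M;\mathbb F_2)=0$ and $D(M)=D(L)$, and put $\alpha(M)=0$ otherwise.

We claim that $\alpha$ has finite rank. Fix a connected $Y$. It is enough to sort its connected fillings into finitely many types, in such a way that $\alpha(X\cup_YX')$ depends only on the types of $X$ and $X'$.

First record whether $H_1(Y;\mathbb F_2)\to H_1(X;\mathbb F_2)$ is onto, and record its kernel. By Mayer–Vietoris, $H_1(X\cup_YX';\mathbb F_2)$ vanishes exactly when both maps are onto and the two kernels span.

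Next fix a representative $f_Y$ of each of the finitely many homotopy classes of maps $Y\to B\pi$. Up to homotopy, a map $X\cup_YX'\to B\pi$ is a pair of extensions of some $f_Y$. For an extension to $X$, record:

- its bordism class relative to $(Y,f_Y)$, which ranges over a torsor under $\Omega^{PL}_d(B\pi)$;
- for each $\chi$, whether $H_*(Y;\chi)\to H_*(X;\chi)$ is onto, and its kernel $K$;
- when that map is onto, the $2N$th power of the torsion of $X$ with respect to a basis of $H_*(Y;\chi)/K$, chosen once for each $K$.

There are only finitely many possible records, since $\mathbb F_\ell$ is finite. The union is $\chi$-acyclic exactly when both maps are onto and the two kernels are complementary. In that case the multiplicativity of torsion [Mil66, §3] expresses its torsion through those of $X$, $X'$, $Y$ and the Mayer–Vietoris sequence. So the two records determine the data of the union. Let the type of $X$ consist of the first record together with the set of all records of extensions, each labeled by its $f_Y$. This proves the claim.

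By Proposition 3 and (ii), $\alpha(L')=\alpha(L)=1$. Hence $D(L')=D(L)$. Let $f:L\to B\pi$ be the classifying map. For each $\ell$, some $f':L'\to B\pi$ has the same data as $f$. There are finitely many homotopy classes of such maps, so a single $f'$ works for infinitely many $\ell$.

The pairs $(L,f)$ and $(L',f')$ are bordant. In particular $f'_*[L']=f_*[L]$, and this class generates $H_d(B\pi)=\mathbb Z/N$. So $f'$ is an isomorphism on fundamental groups.

Since $f$ is $d$-connected, $f'$ lifts to a map $h:L'\to L$, whose degree is congruent to $1$ modulo $N$. Changing $h$ on a top cell alters the degree by any multiple of $N$, so we may take it to be $1$. Then $h$ is a homotopy equivalence on universal covers, and hence is a homotopy equivalence.

For a nontrivial complex character $\chi$, the torsions of $L$ and $L'$ are units of $\mathbb Z[1/N,e^{2\pi i/N}]$, and they reduce to the torsions used above. Their $2N$th powers agree modulo infinitely many primes, so they are equal.

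Because $SK_1(\mathbb Z\pi)=0$ for cyclic $\pi$ [Oli88], the Whitehead torsion of $h$ is represented by a unit $u\in\mathbb Z\pi$. We have just shown that $\chi(u)^{2N}=1$ for every nontrivial $\chi$, and the augmentation of $u$ is $\pm1$. So $u^{2N}=1$. By Higman's theorem on units of finite order, $u\in\pm\pi$. Thus $h$ is simple, and (W1) gives (iii). ∎

**Corollary 3.** *Every fake lens space of odd order $N>1$ and dimension at least five is indistinguishable from infinitely many pairwise nonhomeomorphic ones. For a linear lens space, these may be taken to be smooth and indistinguishable by smooth TQFT's.*

*Proof.* By (W3), $\rho$ takes infinitely many values on the manifolds $L+8x$. A homeomorphism changes $\rho$ at most by a sign and an automorphism of $\pi$. Apply Theorem 2(i) in the appropriate category. ∎

## 5. Remarks

- Infinite indistinguishable families exist in every dimension at least five. If $\mathcal Z$ has dimension $d+1$, then $\mathcal Z(-\times S^1)$ is a TQFT of dimension $d$. So the products with $S^1$ of the smooth manifolds in Corollary 3 are indistinguishable. Infinitely many of them are distinct: a diffeomorphism between two of them gives an $h$-cobordism between the fake lens spaces, and $\rho$ is an $h$-cobordism invariant.

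- For finite $\pi$ the Wall group is finitely generated. Theorem 2(i) then shows that each of its orbits splits into only finitely many indistinguishability classes. We have not determined how much of the quotient $L^s_{d+1}(\mathbb Z\pi)/8$ is visible for a general group.

- The theories of Proposition 3 have characteristic two and are not semisimple. Theorem 3 does not say that complex or unitary theories suffice to separate all inequivalent fake lens spaces.

- The restriction $d\ge5$ is used in Proposition 1. In dimension three a link is far from being determined by its linking form, and the argument gives nothing.

## References

[BHMV95] C. Blanchet, N. Habegger, G. Masbaum and P. Vogel. Topological quantum field theories derived from the Kauffman bracket. *Topology* 34 (1995).

[CW03] S. Chang and S. Weinberger. On invariants of Hirzebruch and Cheeger–Gromov. *Geom. Topol.* 7 (2003).

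[Fun13] L. Funar. Torus bundles not distinguished by TQFT invariants. *Geom. Topol.* 17 (2013).

[GRW26] B. Gripaios and O. Randal-Williams. TQFTs do not detect the Milnor sphere. arXiv:2601.20828.

[Hud70] J. F. P. Hudson. Concordance, isotopy, and diffeotopy. *Ann. of Math.* 91 (1970).

[Ker98] T. Kerler. On the connectivity of cobordisms and half-projective TQFT's. *Comm. Math. Phys.* 198 (1998).

[KRW20] M. Krannich and O. Randal-Williams. Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic. *C. R. Math.* 358 (2020).

[KT08] M. Kreck and P. Teichner. Positivity of topological field theories in dimension at least 5. *J. Topol.* 1 (2008).

[Mil66] J. Milnor. Whitehead torsion. *Bull. Amer. Math. Soc.* 72 (1966).

[Mil71] J. Milnor. *Introduction to Algebraic K-Theory*. Princeton University Press, 1971.

[MW11] T. Macko and C. Wegner. On the classification of fake lens spaces. *Forum Math.* 23 (2011).

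[Nov26] K. Novey. Failure of ordinary TQFTs to distinguish homotopy type. arXiv:2610.05480.

[Oli88] R. Oliver. *Whitehead Groups of Finite Groups*. Cambridge University Press, 1988.

[RSP22] D. Reutter and C. Schommer-Pries. Semisimple field theories detect stable diffeomorphism. arXiv:2206.10031.

[Saw95] S. Sawin. Direct sum decompositions and indecomposable TQFTs. *J. Math. Phys.* 36 (1995).

[Wal99] C. T. C. Wall. *Surgery on Compact Manifolds*, second edition. American Mathematical Society, 1999.
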